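\documentclass[oneside,12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question 1}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kab}{K^{\mathrm{ab}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
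\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title{Isogenies of elliptic curves over abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an isogeny estimate of Masser--W\"ustholz type in which the degree over $\Q$ is replaced by the degree over the maximal abelian extension $\Kab$ of a number field $K$. If an elliptic curve of height $h$ without complex multiplication has a cyclic isogeny of degree $N$ over an extension of $\Kab$ of degree $D$, then $N\ll_{K,\varepsilon}(Dh)^{6+\varepsilon}$. The same bound holds for the primes $p$ at which the mod $p$ Galois image is smaller than $\SL_2(\F_p)$. In particular, isogenies and exceptional primes are uniformly bounded on the non-CM fibres of a family of elliptic curves above the roots of unity.
\end{abstract}

\maketitle

\section{Introduction}

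Let $E$ be an elliptic curve without complex multiplication over a number field of degree $d$, and let $h(E)$ be the maximum of $1$ and the absolute logarithmic Weil height of $j(E)$. The curve $E$ has a rational cyclic subgroup of order $N$ for only finitely many $N$. When $d=1$, Mazur \cite{mazur} and Kenku \cite{kenku} showed that $N\leq 163$. For arbitrary $d$, Masser and W\"ustholz \cite{mw1} proved that $N\leq c(d)h(E)^4$, and Gaudron and R\'emond \cite{gr} sharpened this to
$$N\ll d^2(h(E)+\log d)^2.$$
Such estimates underlie the unconditional effective versions of Serre's open image theorem \cite{serre} that are given in \cite{mw2} and \cite{lombardo}.

Now fix a number field $K$ and let $\Kab$ be its maximal abelian extension. By Serre's theorem, a non-CM curve defined over $\Kab$ still has only finitely many $\Kab$-rational cyclic subgroups. However, the estimates above involve the degree of a number field of definition, and in $\Kab$ this degree is unbounded even on numbers of height zero. This leads to the following problem.

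\begin{question}
Let $E/\Kab$ be an elliptic curve without complex multiplication. Can the degrees of its $\Kab$-rational cyclic isogenies be bounded in terms of $K$ and $h(E)$ alone?
\end{question}

\noindent For lower bounds on the Weil height, the passage from the degree over $\Q$ to the degree over $\Kab$ was made by Amoroso and Dvornicich \cite{ad} and by Amoroso and Zannier \cite{az}. The closest result to Question 1 that we know is due to Baker and Petsche \cite{bp}. They give explicit bounds for the torsion of an elliptic curve over the maximal cyclotomic extension of a totally real field. Their argument needs the torsion points themselves to lie in that field, so it does not apply to the kernel of an isogeny. We know of no earlier answer to Question 1, even for $K=\Q$.

Our main result answers it affirmatively, with a polynomial bound, and allows finite extensions of $\Kab$.

\begin{theorem}\label{thmisogeny}
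Let $K$ be a number field and let $\varepsilon>0$. There is an effectively computable constant $c(K,\varepsilon)$ with the following property. Let $L/\Kab$ be an extension of finite degree $D$ and let $E/L$ be an elliptic curve without complex multiplication. If $E$ has an $L$-rational cyclic subgroup of order $N$, then
$$N\leq c(K,\varepsilon)\,(D\,h(E))^{6+\varepsilon}.$$
\end{theorem}

\begin{remark}
Curves with complex multiplication have to be excluded, and $\Kab$ cannot be replaced by the maximal solvable extension of $K$ (see Example \ref{exsharp}). We do not expect the exponent $6$ to be optimal. We do not obtain a bound that is independent of the height.
\end{remark}

The method also applies to Cartan subgroups. This gives a relative form of the main result of \cite{mw2}.

\begin{theorem}\label{thmserre}
Let $K,\varepsilon,L,D$, and $E$ be as in Theorem \ref{thmisogeny}. There is an effectively computable constant $c'(K,\varepsilon)$ such that $\Gal(L(E[p])/L)\cong\SL_2(\F_p)$ for every prime $p>c'(K,\varepsilon)(D\,h(E))^{6+\varepsilon}$.
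\end{theorem}

As an application we obtain uniform bounds in families, although the fields of definition of the fibres have unbounded degree.

\begin{corollary}\label{corfamily}
Let $\mathcal{E}$ be a Weierstrass equation with coefficients in $K[T_1,\dots,T_n]$. There is a constant $B$ such that the following holds for every $n$-tuple $\zeta$ of roots of unity for which $\mathcal{E}_\zeta$ is an elliptic curve without complex multiplication.
\begin{enumerate}
\item Every $\Kab$-rational cyclic isogeny of $\mathcal{E}_\zeta$ has degree at most $B$.
\item We have $\Gal(\Kab(\mathcal{E}_\zeta[p])/\Kab)\cong\SL_2(\F_p)$ for every prime $p>B$.
\end{enumerate}
\end{corollary}

The main step is Theorem \ref{thmgcd}. It says that two points of small height on a modular curve of large level cannot be congruent at a large proportion of the places above a prime $\ell$, unless they are related by a cyclic isogeny of degree divisible by $\ell^2$. It can be viewed as an arithmetic counterpart of the work of Hwang and To \cite{ht} on intersections with the diagonal in the square of a curve. To prove it we construct an effective sum of Hecke correspondences which acts as zero on the Jacobian, has small degree, and contains the diagonal with large multiplicity. Hecke correspondences were used for upper bounds on heights by Parent \cite{parent}, whereas here they give lower bounds. As in \cite{ad} and \cite{az}, an abelian extension then supplies the congruences.

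Throughout, implied constants are effective and depend at most on $\varepsilon$ unless indicated otherwise. The value of $\varepsilon$ may change from line to line. For a place $v$ of a number field $F$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v=[F_v:\Q_v]/[F:\Q]$. Sums over places are taken in any number field over which all the objects involved are defined. We fix an embedding $\Qbar\subset\CC$.

\section{A positive relation between Hecke correspondences}

The aim of this section is to construct the correspondence described above. We start by fixing notation for the modular curves that we need. General references are \cite{dr} and \cite{km}.

\begin{definition}
An order $R\subset M_2(\Z)$ of index $N$ is of \emph{Borel type} if it consists of the matrices whose lower left entry is divisible by $N$. It is of \emph{Cartan type} if $N=p^2$ for an odd prime $p$ and $R$ is the inverse image of a subalgebra of $M_2(\F_p)$ isomorphic to $\F_p\times\F_p$ or to $\F_{p^2}$.
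\end{definition}

From now on $R$ is an order of one of these types, with $N\geq3$. Put $\widehat R=R\otimes\widehat\Z$, $G=\widehat R^\times$, and $\Gamma=R\cap\SL_2(\Z)$. Let $Y/\Q$ be the coarse moduli space of pairs $x=(E_x,GP)$, where $P$ is a basis of the full Tate module of $E_x$, written as a column. Let $X$ be its compactification and let $J$ be the Jacobian of $X$. In the Borel case $X=X_0(N)$. Since $\det G=\widehat\Z^\times$, we have $Y(\CC)=\Gamma\backslash\HH$, where $z$ corresponds to $\CC/(\Z z+\Z)$ with the basis $(z,1)$. The degree $\psi$ of $j\colon X\to\mathbb{P}^1$ satisfies $N/2\leq\psi\leq N^2$.

Let $x=\Gamma z$ and let $P$ be the corresponding basis. For $\alpha\in\GL_2^+(\Q)$ we write $\alpha x=\Gamma\alpha z$. If $\alpha\in\widehat R$ has determinant in $n\widehat\Z^\times$, then there are an isogeny $\varphi\colon E'\to E_x$ of degree $n$ and a basis $P'$ with $\varphi(P')=\alpha P$, and we write $\alpha x=(E',GP')$. The two notations agree on $R$. By strong approximation the natural map
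\begin{equation}\label{eqcosets}
\Gamma\backslash\{\alpha\in R:\det\alpha=n\}\longrightarrow G\backslash\{\alpha\in\widehat R:\det\alpha\in n\widehat\Z^\times\}
\end{equation}
is a bijection. Let $r(n)$ be the cardinality of these sets. Finally, let $R^\sharp\supset R$ be the dual lattice of $R$ for the form $\tr(\alpha\beta^*)$, where $\beta^*$ is the adjugate of $\beta$. A subscript $+$ denotes the subset of elements of positive determinant.

\begin{lemma}\label{lemcount}
\begin{enumerate}
\item We have $R^\sharp=Rw^{-1}$ for some $w\in M_2(\Z)$ with $\det w=N$.
\item We have $r(n)\ll n^{1+\varepsilon}$, uniformly in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Proof of Part (i):} In the Borel case take $w=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$. In the Cartan case let $\mathcal{A}$ be the image of $R$ in $M_2(\F_p)$. Then $pR^\sharp$ is the inverse image of $\mathcal{A}^\perp$. Choose $\gamma\in\SL_2(\Z)$ whose reduction normalizes $\mathcal{A}$ and does not centralize it. Then $\mathcal{A}^\perp=\mathcal{A}\gamma$, and we take $w=p\gamma^{-1}$.

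{\it Proof of Part (ii):} The function $r$ is multiplicative, so it suffices to show that $r(p^k)\leq4(k+1)p^k$. Recall that a $\Z_p$-lattice of rank two has at most $2p^i$ sublattices of index $p^i$.

Suppose that $R\otimes\Z_p$ is the ring of endomorphisms preserving two lattices $\Lambda'\subset\Lambda$ of row vectors with cyclic quotient. This covers all cases except that of a non-split Cartan order at its own prime. The coset of $\alpha$ is determined by the pair $(\Lambda\alpha,\Lambda'\alpha)$. Put $p^i=[\Lambda:\Lambda\alpha+\Lambda']$, so that $0\leq i\leq k$. The lattice $\Lambda\alpha+\Lambda'$ is determined by $i$, which leaves at most $2p^{k-i}$ choices for $\Lambda\alpha$. The lattice $\Lambda'\alpha$ has index $p^i$ in $\Lambda\alpha\cap\Lambda'$, which leaves at most $2p^i$ choices for it. The bound follows.

In the remaining case every non-unit of $R\otimes\Z_p$ lies in $pM_2(\Z_p)$. Hence $r(p)=0$ and $r(p^k)\leq2\psi p^{k-2}\leq2p^k$ for $k\geq2$.
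\end{proof}

For a cusp form $f\in S_2(\Gamma)$ define $f|\alpha$ by $(f|\alpha)\,dz=\alpha^*(f\,dz)$, where $\alpha^*$ now denotes pullback. The next identity expresses the modularity of the generating series of the Hecke operators. It is an instance of the theta correspondence of Shimizu \cite{shimizu}. We include a proof because we rely on all the coefficients being positive.

\begin{proposition}\label{propidentity}
For every $t>0$ and every $f\in S_2(\Gamma)$ we have
$$\sum_{\alpha\in\Gamma\backslash R_+}e^{-2\pi t\det\alpha}f|\alpha+\frac{1}{Nt^2}\sum_{\alpha\in\Gamma\backslash R^\sharp_+}e^{-2\pi\det\alpha/t}f|\alpha=0.$$
\end{proposition}

\begin{proof}
Let $z,z'\in\HH$. For $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in M_2(\RR)$ put $u_1=az+b$, $u_2=cz+d$, and
$$\xi_+=\frac{u_1-\overline{z'}u_2}{2\sqrt{\im z\im z'}},\qquad \xi_-=\frac{u_1-z'u_2}{2\sqrt{\im z\im z'}}.$$
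The map $\alpha\mapsto(\xi_+,\xi_-)$ identifies $M_2(\RR)$ with $\CC^2$, and $\det\alpha=|\xi_+|^2-|\xi_-|^2$. Let
$$\phi_t(\alpha,z')=\overline{\xi_+}^{\,2}\exp\bigl(-2\pi t(|\xi_+|^2+|\xi_-|^2)\bigr).$$
This is a Gaussian multiplied by a harmonic polynomial of degree two. Its Fourier transform with respect to $\tr(\alpha\beta^*)$ is therefore $-t^{-4}\phi_{1/t}$. The lattice $R$ has covolume $N$, so Poisson summation gives
\begin{equation}\label{eqpoisson}
\sum_{\alpha\in R}\phi_t(\alpha,z')=-\frac{1}{Nt^4}\sum_{\alpha\in R^\sharp}\phi_{1/t}(\alpha,z').
\end{equation}

The function $\Phi(\alpha,z')=\phi_t(\alpha,z')f(z')\im z'$ satisfies $\Phi(\gamma\alpha,\gamma z')=\Phi(\alpha,z')$ for $\gamma\in\Gamma$. We sum it over $\alpha\in\Lambda$, where $\Lambda$ is $R$ or $R^\sharp$, and integrate over $\Gamma\backslash\HH$ against the hyperbolic measure. Everything converges absolutely because $f$ is cuspidal, so we may unfold each $\Gamma$-orbit in $\Lambda$.

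The orbit of $0$ contributes nothing. If $\alpha$ has rank one, we may assume that $u_2=0$ after a change of variable in $\SL_2(\Z)$. Then $\phi_t$ depends only on $\im z'$. The unfolded integral is over a vertical strip, and it vanishes because $f$ has no constant term at any cusp.

Suppose that $n=\det\alpha\neq0$, and let $z_0$ be whichever of $\alpha z$ and $\overline{\alpha z}$ lies in $\HH$. The orbit contributes twice the integral over $\HH$ of
$$\Phi(\alpha,z')=\frac{\overline{u_2}^{\,2}}{4\im z}\,(z'-\overline{\alpha z})^2f(z')\,e^{-2\pi t|n|\cosh d(z',z_0)}.$$
The last factor is radial about $z_0$ and has integral $e^{-2\pi t|n|}/(t|n|)$. The rest is holomorphic in $z'$. By the mean value property, the integral is $0$ if $n<0$, and it is $-t^{-1}e^{-2\pi tn}(f|\alpha)(z)\im z$ if $n>0$. Applying this computation to both sides of \eqref{eqpoisson} proves the proposition.
\end{proof}

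A double coset $\delta\in\Gamma\backslash R_+^\sharp/\Gamma$ defines a correspondence $T_\delta\colon x\mapsto\sum_{\alpha\in\Gamma\backslash\delta}(\alpha x)$ on $X$, and hence an element of $\End(J_\CC)$.

\begin{corollary}\label{corrational}
There is a function $c\colon\Gamma\backslash R^\sharp_+/\Gamma\to\Q_{\geq0}$ with finite support such that
\begin{enumerate}
\item $\sum_\delta c(\delta)T_\delta=0$ in $\End(J_\CC)\otimes\Q$,
\item $c(\alpha)\geq1$ for every $\alpha\in R_+$ with $\det\alpha\leq4N^{1/3}$,
\item $c(\alpha)\ll\mathbf{1}_R(\alpha)\exp(-N^{-1/3}\det\alpha)+N^{-1/3}\exp(-N^{1/3}\det\alpha)$ for every $\alpha$.
\end{enumerate}
\end{corollary}

\begin{proof}
The algebra $\End(J_\CC)\otimes\RR$ acts faithfully on $S_2(\Gamma)$. So Proposition \ref{propidentity} with $t=N^{-1/3}$, multiplied by $2e^{8\pi}$, gives an absolutely convergent relation $\sum c_0(\delta)T_\delta=0$. The function $c_0$ is strictly positive, it satisfies (iii), and it is at least $2$ on the finitely many double cosets in (ii).

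Choose a finite set $\mathcal{B}$ of double cosets for which the $T_\delta$ form a basis of the $\Q$-span of all the $T_\delta$. Outside $\mathcal{B}$, truncate $c_0$ to a large finite set and approximate the remaining values closely by rational numbers. Then (i) determines rational values on $\mathcal{B}$, and these are as close as we like to those of $c_0$. We can thus arrange that $0\leq c\leq2c_0$ everywhere and that (ii) holds.
\end{proof}

We fix such a function. For $x\in Y(\Qbar)$ we define the effective $\Q$-divisor
$$Z(x)=\sum_{\alpha\in\Gamma\backslash R^\sharp_+}c(\alpha)(\alpha x)=\sum_{x'\in Y(\Qbar)}\mu_x(x')(x').$$
We write $h(x)=h(E_x)$.

\begin{lemma}\label{lemdivisor}
Let $x\in Y(\Qbar)$ be a non-CM point.
\begin{enumerate}
\item The divisor $Z(x)$ is $\Q$-linearly equivalent to $\kappa\, j^*(\infty)$, where $\kappa=\deg Z(x)/\psi\ll N^\varepsilon$.
\item We have $\sum_{x'}\mu_x(x')h(x')\ll N^{1+\varepsilon}h(x)$.
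\item Let $y\in Y(\Qbar)$. If $E_y$ is not isogenous to $E_x$, then $\mu_x(y)=0$. Otherwise $\mu_x(y)\ll1+N^{1/6}n_0^{-1/2}$, where $n_0$ is the least determinant of an element $\alpha_0\in R_+$ with $\alpha_0x=y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Corollary \ref{corrational} the divisor $Z(x)$ is $\Q$-linearly equivalent to the image of a cusp, which is supported on the cusps. Cuspidal divisors of degree zero are torsion by the Manin--Drinfeld theorem \cite{drinfeld}. Moreover, Lemma \ref{lemcount} gives
$$\deg Z(x)\ll\sum_{n\geq1}r(n)\bigl(e^{-n/N^{1/3}}+N^{-1/3}e^{-n/N^{2/3}}\bigr)\ll N^{1+\varepsilon}.$$
This proves (i).

For $\alpha\in R^\sharp_+$ the matrix $N\alpha$ is integral, so $E_{\alpha x}$ and $E_x$ are related by an isogeny of degree $N^2\det\alpha$. An isogeny of degree $n$ changes the Weil height of the $j$-invariant by at most $10+12\log n$ (see \cite[Theorem 1.1]{pazuki}). Inserting this in the sum above proves (ii).

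Since $x$ is not a CM point, the cosets $\Gamma\alpha$ with $\alpha x=y$ are represented by the positive rational multiples of a single matrix. Those in $R$ are the integer multiples of $\alpha_0$. Those in $R^\sharp$ are the integer multiples of a matrix of determinant at least $1/N$. Hence
$$\mu_x(y)\ll\sum_{k\geq1}e^{-k^2n_0/N^{1/3}}+N^{-1/3}\sum_{k\geq1}e^{-k^2/N^{2/3}},$$
which proves (iii).
\end{proof}

\section{Sup norms of modular functions}

In this section we bound the size of a function on $X$ in terms of its divisor, with a loss that is only logarithmic in $N$. For $k\geq1$ let $\mathcal{L}(k)$ be the space of $f\in\Qbar(X)$ whose polar divisor is at most $k\,j^*(\infty)$. For a nonzero $f\in\mathcal{L}(k)$, the norm of $f$ to $\Qbar(j)$ is a polynomial $\Nm f=a\prod_i(j-j_i)$ of degree at most $k\psi$. We put
$$\mathcal{M}_v(f)=\frac1\psi\Bigl(\log|a|_v+\sum_i\log^+|j_i|_v\Bigr).$$

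If $v$ is archimedean, let $\|f\|_v$ be the supremum of $|f|_v/\max(1,|j|_v)^k$ on $Y(\CC)$. If $v$ is finite, we view $f$ as a function on $X(12N)$ and let $\|f\|_v$ be the largest absolute value of a coefficient of its $q^{1/12N}$-expansions at all the cusps. In both cases
\begin{equation}\label{eqeval}
|f(y)|_v\leq\|f\|_v\max(1,|j(y)|_v)^k
\end{equation}
for every point $y$ of $Y$. Indeed, for finite $v$, the $i$-th elementary symmetric function of the conjugates of $f$ over $\Qbar(j)$ is a polynomial in $j$ of degree at most $ik$. Its $q$-expansion, and hence its coefficients, are bounded by $\|f\|_v^i$.

\begin{proposition}\label{propnorm}
Let $f\in\mathcal{L}(k)$ be nonzero.
\begin{enumerate}
\item If $v$ is archimedean, then $\log\|f\|_v\leq\mathcal{M}_v(f)+O(k\log N)$.
\item If $v$ lies above a prime $p$, then $\log\|f\|_v\leq\mathcal{M}_v(f)+8k\log p$. The last term can be omitted when $p\nmid12N$.
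\end{enumerate}
\end{proposition}

Part (i) is a variant of Elkies's smoothing argument for Green functions (see \cite[Chapter VI]{lang}). Part (ii) follows the method of \cite[Chapter VII, \S3]{dr}.

\begin{proof}
{\it Proof of Part (i):} Consider the nonnegative function
$$u=\log\|f\|_v-\log|f|+\frac k2\log(1+|j|^2)$$
on $\Gamma\backslash\HH$. By the maximum principle the supremum defining $\|f\|_v$ is attained at a point $z_0$ with $|j(z_0)|=1$. There we have $u(z_0)\leq k$.

Let $\mathsf{A}$ be the operator of averaging over hyperbolic discs of radius one. The function $\log|f|$ is subharmonic. The hyperbolic Laplacian of $\log(1+|j|^2)$ is bounded, since it is $\SL_2(\Z)$-invariant and tends to zero at the cusp. Hence $\mathsf{A}u\leq u+O(k)$ everywhere, and by iteration
\begin{equation}\label{eqwalk}
\mathsf{A}^nu(z_0)\ll nk\qquad\text{for all }n\geq1.
\end{equation}

By Selberg's theorem \cite{selberg}, the spectrum of the Laplacian on the orthogonal complement of the constants in $L^2(\Gamma\backslash\HH)$ lies in $[3/16,\infty)$. The operator $\mathsf{A}$ is a function of the Laplacian, given by the mean of the spherical function over the unit disc (see \cite[Chapter 1]{iwaniec}). So its norm on this complement is at most an absolute constant $\vartheta<1$.

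Write $\mathsf{A}g(z)=\langle g,a_z\rangle$ and $\Omega=\{z\in\Gamma\backslash\HH:|j(z)|\leq1\}$. The function $a_z$ is nonnegative with integral one. For $z\in\Omega$ it is bounded by an absolute constant, because $z$ is $\SL_2(\Z)$-equivalent to a point of a fixed compact set. Let $V=\pi\psi/3$ be the volume of $\Gamma\backslash\HH$. For $z\in\Omega$ the kernel of $\mathsf{A}^n$ at $(z_0,z)$ is
$$\langle\mathsf{A}^{n-2}a_{z_0},a_z\rangle=V^{-1}+O(\vartheta^n).$$
This is at least $1/(2V)$ for a suitable $n\ll\log N$. The volume of $\Omega$ is a fixed multiple of $V$ and $u\geq0$, so \eqref{eqwalk} shows that the mean of $u$ over $\Omega$ is $O(k\log N)$. On the other hand, the mean of $\log|f|$ over $\Omega$ equals that of $\psi^{-1}\log|\Nm f|$, which is at most $\mathcal{M}_v(f)+k\log2$. This proves (i).

{\it Proof of Part (ii):} Write $12N=p^eN'$ with $p\nmid N'$, so that $N'\geq3$. Consider the Katz--Mazur model of $X(12N)$ over $W=W(\overline{\F}_p)[\zeta_{p^e}]$. It is regular and its special fibre is reduced. The irreducible components of the special fibre are smooth, each of them contains a cusp, and $\SL_2(\Z)$ permutes them transitively. If $e=0$ there is one component. If $e>0$ there are $\nu=p^{e-1}(p+1)$ components, and all of them pass through the unique point above each supersingular point of $X(N')$ (see \cite[Theorems 5.1.1, 10.9.1, and 13.7.6]{km}).

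Let $|f|_C$ be the absolute value of $f$ along a component $C$. It is computed by the expansion of $f$ at any cusp on $C$. Thus $\log\|f\|_v$ is the maximum of the numbers $\log|f|_C$, and by Gauss's lemma $\mathcal{M}_v(f)$ is their mean. This settles the case $e=0$.

Let $e>0$. Taking the norm of $f$ from its field of coefficients multiplies $k$ and all the $\log|f|_C$ by the same integer. So we may assume that $f$ is defined over $W[1/p]$. After scaling, its orders $m_C$ along the components are nonnegative and $m_{C_0}=0$ for some $C_0$. Then $f\Delta^k$ is a section of $\omega^{12k}$ on the model. Its restriction to $C_0$ is nonzero and vanishes to order at least $\sum_Cm_C$ at each supersingular point.

Let $s$ be the number of supersingular points. The Hasse invariant has simple zeros, so $\omega$ has degree $s/(p-1)$ on $X(N')$. It therefore has degree
$$\frac{|\SL_2(\Z/p^e\Z)|}{\nu}\cdot\frac{s}{p-1}=p^{2e-1}s$$
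on $C_0$. Hence $\sum_Cm_C\leq12kp^{2e-1}$. The ramification index of $W$ is $p^{e-1}(p-1)$, and we conclude that
$$\log\|f\|_v-\mathcal{M}_v(f)=\frac{\sum_Cm_C}{\nu\,p^{e-1}(p-1)}\log p\leq\frac{12kp}{p^2-1}\log p\leq8k\log p.\qedhere$$
\end{proof}

For $f\in\mathcal{L}(k)$ and $m\geq0$ put
$$f^{[m]}=\frac{j^m(j-1728)^m}{m!}\,\frac{d^mf}{dj^m}.$$
The map $j$ ramifies only above $0$, $1728$, and $\infty$, so $f^{[m]}\in\mathcal{L}(k+m)$. Its norms are taken with respect to this space.

\begin{lemma}\label{lemderivative}
If $v$ is archimedean, then $\|f^{[m]}\|_v\leq e^{O(k+m)}\|f\|_v$. If $v$ is finite, then $\|f^{[m]}\|_v\leq|12N|_v^{-2m}\|f\|_v$.
\end{lemma}

\begin{proof}
For archimedean $v$, Cauchy's inequality on discs of radius one in the $j$-plane gives the bound above the circle $|j|=2000$. The maximum principle, applied to $f^{[m]}$ inside this circle and to $f^{[m]}/j^{k+m}$ outside it, gives the bound everywhere.

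For finite $v$, let $f=\sum a_nq^{n/12N}$ be the expansion at a cusp. We have $q\in j^{-1}+j^{-2}\Z[[j^{-1}]]$. So replacing $j$ by $j(1+T)$ replaces $q$ by $q(1+Tg)$ for some $g\in\Z[[q,T]]$. It follows that $f^{[m]}$ is $(j-1728)^m$ times the coefficient of $T^m$ in $\sum a_nq^{n/12N}(1+Tg)^{n/12N}$. The claim holds because $(12N)^{2i}\binom{n/12N}{i}$ is an integer.
\end{proof}

\section{Congruences between points of modular curves}

We now combine the previous two sections. Let $\ell\nmid6N$ be a prime. The curve $X$ has a smooth proper model $\mathcal{X}/\Z_\ell$. The map $j$ is \'etale on $\mathcal{X}$ away from the three disjoint sections $0$, $1728$, and $\infty$, and it is tamely ramified above them. By Abhyankar's lemma, every residue disc has a coordinate $s$ of one of the following two kinds.
\begin{itemize}
\item If the disc contains no cusp, then $j-j_0=s^e$ with $e\leq3$. Here we take $j_0=0$ or $1728$ if $j$ reduces to one of these values, and otherwise $e=1$.
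\item If the disc contains a cusp, then $1/j=s^e$, where $e\mid N$ is the width of the cusp.
\end{itemize}
The same description applies to the fine moduli scheme $X(N)$.

\begin{definition}
Let $x,y\in X(\Qbar)$ and let $v\mid\ell$. We put $\lambda_v(x,y)=-\log|s(x)-s(y)|_v$ if $x$ and $y$ lie in the same residue disc, and $\lambda_v(x,y)=0$ otherwise. This does not depend on the coordinate $s$. We put $\lambda_\ell(x,y)=\sum_{v\mid\ell}n_v\lambda_v(x,y)$.
\end{definition}

\begin{theorem}\label{thmgcd}
Assume that $N$ exceeds a suitable absolute constant, and let $\ell\nmid6N$ be a prime. Let $x,y\in Y(\Qbar)$ be distinct non-CM points such that no cyclic isogeny $E_y\to E_x$ has degree divisible by $\ell^2$. Then
$$\lambda_\ell(x,y)\ll N^{-1/6+\varepsilon}(h(x)+h(y)).$$
\end{theorem}

We first show that a congruence between $x$ and $y$ forces many points of $Z(x)$ to be close to $y$.

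\begin{lemma}\label{lemzeros}
Under the assumptions of Theorem \ref{thmgcd}, for every $v\mid\ell$ we have
$$\sum_{x'\neq y}\mu_x(x')\lambda_v(x',y)\gg N^{1/6}(1+\mu_x(y))\,\lambda_v(x,y).$$
\end{lemma}

\begin{proof}
We may assume that $\lambda=\lambda_v(x,y)$ is positive. Put $A=\lfloor N^{1/6}\rfloor$. The scalar matrices $1,\dots,A$ show that $\mu_x(x)\geq A$. This proves the lemma when $E_x$ and $E_y$ are not isogenous.

Suppose that they are isogenous. Let $\alpha_0$ and $n_0$ be as in Lemma \ref{lemdivisor}, and put $B=\lfloor N^{1/6}n_0^{-1/2}\rfloor$. The matrix $\alpha_0$ is a primitive integral matrix multiplied by a divisor of $N$, so our assumption gives $\ell^2\nmid n_0$. Call a coset $G\beta$ in \eqref{eqcosets} \emph{close} if $n\leq4N^{1/3}$ and $\lambda_v(\beta x,y)\geq\lambda/3$. We claim that there are at least $A(1+B)/12$ close cosets. Each of them has weight at least one in $Z(x)$, while $\mu_x(y)\ll1+B$. For large $N$ the claim therefore implies the lemma.

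{\it Case 1: The residue disc contains no cusp.} On residue discs the map $X(N)\to X$ has the form $s\mapsto s^e$ with $e\leq3$. So $x$ and $y$ have lifts to $X(N)$ which agree modulo an ideal $\mathfrak{a}$ with $-\log|\mathfrak{a}|_v\geq\lambda/3$. Here $\mathfrak{a}$ is a nonzero ideal in the ring of integers $\mathcal{O}$ of a large finite extension of $\Q_\ell$. We obtain smooth models of $E_x$ and $E_y$ over $\mathcal{O}$ and an isomorphism $\iota\colon E_y\to E_x$ over $\mathcal{O}/\mathfrak{a}$ which respects the level structures.

Let $\varphi\colon E_y\to E_x$ be the isogeny of degree $n_0$ given by $\alpha_0$, so that $\varphi(P_y)=\alpha_0P$ for bases $P$ and $P_y$ representing $x$ and $y$. On the prime-to-$\ell$ Tate modules we have $\iota(P_y)=gP$ for some $g\in G$. The endomorphism $\theta=\varphi\iota^{-1}$ of $E_x$ modulo $\mathfrak{a}$ is not an integer. Indeed, if $\theta=a\in\Z$, then $n_0=a^2$ and hence $\ell\nmid a$. Since $\alpha_0=ag$ away from $\ell$, we would get $\alpha_0/a\in\Gamma$ and $x=y$. It follows that $\Z[\theta]$ is an imaginary quadratic order.

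For $1\leq a\leq A$ and $0\leq b\leq B$, the isogeny $a\iota+b\varphi$ has degree at most $(a+b\sqrt{n_0})^2\leq4N^{1/3}$. For fixed $b$ the degree is a monic quadratic polynomial in $a$. Since $\ell\geq5$ and $A$ is large, it is prime to $\ell$ for at least $A/2$ values of $a$. For these values the isogeny is \'etale, so it lifts to an isogeny $E'\to E_x$ over $\mathcal{O}$ with $E'\equiv E_y$ modulo $\mathfrak{a}$. The basis $P_y$ lifts to $E'$ away from $\ell$. The resulting point of $Y$ is congruent to $y$ modulo $\mathfrak{a}$. It equals $\beta x$, where $\beta\in\widehat R$ is $ag+b\alpha_0$ away from $\ell$ and is a unit at $\ell$. Thus $G\beta$ is close.

If two pairs $(a,b)$ give the same coset, then the corresponding elements $a+b\theta$ differ by a unit of the field $\Q(\theta)$. There are at most six such units, and the claim follows.

{\it Case 2: The residue disc contains a cusp of width $e$.} Now $E_x$ and $E_y$ are Tate curves, with parameters $q_x$ and $q_y$, and we may take $s=q^{1/e}$ as the coordinate. We first check that
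\begin{equation}\label{eqtate}
|s(x)-s(y)|_v=\max(|s(x)|_v,|s(y)|_v).
\end{equation}
This is clear unless $|q_x|_v=|q_y|_v$. A cyclic isogeny between the two curves has degree $ad$, where $q_x^a=q_y^d$. If $|q_x|_v=|q_y|_v$, then $a=d$, and so $\ell\nmid d$. In that case $s(x)/s(y)\neq1$ is a root of unity of order prime to $\ell$, which gives \eqref{eqtate}.

Let $P_q$ be the basis of the Tate module of the Tate curve formed by a compatible system $(q^{1/n})$ and a fixed compatible system $(\zeta_n)$ of primitive roots of unity. Write $P=\gamma P_{q_x}$ with $\gamma\in\GL_2(\widehat\Z)$. The cusp is determined by $\gamma$, and $\gamma\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)\gamma^{-1}$ lies in $G$ exactly when $u\in e\widehat\Z$. Hence the matrices
$$\beta=\gamma\begin{pmatrix}d&eb\\0&d\end{pmatrix}\gamma^{-1},\qquad1\leq d\leq A,\quad0\leq b<d,$$
lie in $\widehat R$ and represent distinct cosets. The point $\beta x$ is the Tate curve with the basis $\gamma P_{q'}$, where $q'^{\,1/n}=q_x^{1/n}\zeta_{nd}^{eb}$, the isogeny being induced by the $d$-th power map. So $\beta x$ lies in the same residue disc as $x$, and $|s(\beta x)|_v=|s(x)|_v$. By \eqref{eqtate} all these cosets are close. There are $A(A+1)/2$ of them and $B\leq A$, so the claim holds in this case too.
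\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgcd}]
By Lemma \ref{lemdivisor} there are positive integers $M$ and $k=M\kappa$ and a function $f\in\mathcal{L}(k)$ with divisor $MZ(x)-k\,j^*(\infty)$. The roots of $\Nm f$ are the $j$-invariants of the points of $MZ(x)$. Hence Proposition \ref{propnorm} and Lemma \ref{lemdivisor} give
\begin{equation}\label{eqheight}
\sum_vn_v\log\|f\|_v\leq\frac M\psi\sum_{x'}\mu_x(x')h(x')+O(k\log N)\ll MN^\varepsilon h(x).
\end{equation}
Let $m=M\mu_x(y)$ be the order of $f$ at $y$. Since $j(y)\neq0,1728$, the algebraic number $f^{[m]}(y)$ is nonzero. At the places $v\nmid\ell$ we bound it by \eqref{eqeval} and Lemma \ref{lemderivative}.

Let $v\mid\ell$, and let $s$ be a coordinate on the residue disc of $y$ as at the start of this section. Put $g=f$ if the disc contains no cusp, and $g=f/j^k$ otherwise. By \eqref{eqeval}, $g$ is a power series in $s$ bounded by $\|f\|_v$. Dividing out its zeros, we can write
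$$g=(s-s(y))^m\prod_{x'\neq y}(s-s(x'))^{M\mu_x(x')}\cdot g_1,$$
where $x'$ runs over the points of $Z(x)$ in the disc and $g_1$ is again bounded by $\|f\|_v$. For both kinds of coordinate we have $|j(j-1728)\,ds/dj|_v\leq\max(1,|j|_v)$. Therefore
$$\log|f^{[m]}(y)|_v\leq\log\|f\|_v+(k+m)\log^+|j(y)|_v-M\sum_{x'\neq y}\mu_x(x')\lambda_v(x',y).$$

We now apply the product formula to $f^{[m]}(y)$, use \eqref{eqheight}, and divide by $M$. This gives
\begin{align*}
\sum_{v\mid\ell}n_v\sum_{x'\neq y}\mu_x(x')\lambda_v(x',y)&\ll N^\varepsilon h(x)+(\kappa+\mu_x(y))(h(y)+\log N)\\
&\ll N^\varepsilon(1+\mu_x(y))(h(x)+h(y)).
\end{align*}
Comparing this with Lemma \ref{lemzeros} finishes the proof.
\end{proof}

\begin{example}
The condition on $\ell^2$ in Theorem \ref{thmgcd} cannot be dropped. Fix a non-CM curve $E$ over a number field, with good supersingular reduction at a prime $\mathfrak{l}\mid\ell$ and with two rational subgroups $C_1\neq C_2$ of order $\ell$. Let $C\subset E$ be any cyclic subgroup of order $N$, and let $x_i\in X_0(N)$ be given by $E/C_i$ and the image of $C$. Both isogenies $E\to E/C_i$ reduce to the Frobenius map, so $x_1\equiv x_2$ modulo $\mathfrak{l}$. Thus $\lambda_\ell(x_1,x_2)$ is bounded below independently of $N$, while $h(x_1)$ and $h(x_2)$ do not depend on $N$.
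\end{example}

\section{Isogenies over abelian extensions and an application to Serre's open image theorem}

In this final section we prove the results stated in the introduction. Let $K$ be a number field and let $E/\Qbar$ be a non-CM elliptic curve. We call $\ell$ an \emph{isogeny prime} of $E$ if a model of $E$ over $K(j(E))$ has a rational subgroup of order $\ell$. This does not depend on the model, and by \cite{serre} there are only finitely many isogeny primes. The following observation is due to Elkies \cite{elkies}.

\begin{lemma}\label{lemtree}
Assume that $\ell$ is not an isogeny prime of $E$. Then every cyclic isogeny from $E$ to one of its $\Gal(\Qbar/K)$-conjugates has degree prime to $\ell$.
\end{lemma}

\begin{proof}
The curves isogenous to $E$, taken up to isogenies of degree prime to $\ell$, are the vertices of a tree whose edges are the $\ell$-isogenies. The group $S$ of those $\tau\in\Gal(\Qbar/K)$ for which $E^\tau$ is isogenous to $E$ acts on this tree. The orbit of the vertex $[E]$ is finite, so it has a centre, which is fixed by $S$. If the orbit has more than one element, then the centre is not $[E]$. The subgroup $\Gal(\Qbar/K(j(E)))$ then fixes the first edge of the path from $[E]$ to the centre. This edge is a rational subgroup of order $\ell$, contrary to our assumption.
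\end{proof}

The next proof uses the dichotomy between Frobenius and inertia from \cite{ad} and \cite{az}.

\begin{proposition}\label{propmain}
Let $x\in Y(\Qbar)$ be a non-CM point of degree at most $D$ over $\Kab$. Let $\ell\nmid6N$ be a prime which splits completely in $K$ and is not an isogeny prime of $E_x$. Then
$$N^{1/6-\varepsilon}\ll\ell\,[K:\Q]\,D\,h(x).$$
\end{proposition}

\begin{proof}
We may assume that $N$ is large. Let $\mathbf{x}$ be the sum of the conjugates of $x$ over $\Kab$. The field of definition of this divisor over $K$ is a finite abelian extension $F/K$. Fix a prime $\mathfrak{l}$ of $K$ above $\ell$. The places $v\mid\mathfrak{l}$ satisfy $\sum n_v=1/[K:\Q]$. For such a place, let $\mathcal{O}$ be the ring of integers of a large finite extension of $F_v$. We identify divisors with their closures in $\mathcal{X}$.

{\it Case 1: The prime $\mathfrak{l}$ ramifies in $F$.} Since $F/K$ is abelian, the ramification groups $I_0\supset I_1\supset\cdots$ are the same at all the places above $\mathfrak{l}$. The group $I_0$ is a quotient of $\Z_\ell^\times$, so it is cyclic, say of order $e$. Let $I_i$ be the last nontrivial ramification group. If $i=0$, then $e\leq\ell-1$. If $i>0$, then $|I_i|=\ell$, and the Hasse--Arf theorem gives $i\geq e/\ell$. In both cases $(i+1)/e\geq1/\ell$.

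Choose $\sigma\neq1$ in $I_i$. For every $v\mid\mathfrak{l}$ it acts trivially on the integers of $F_v$ modulo an ideal $\mathfrak{b}$ with $-\log|\mathfrak{b}|_v\geq(\log\ell)/\ell$. So the divisors $\mathbf{x}$ and $\sigma\mathbf{x}$ agree modulo $\mathfrak{b}$. Evaluating a local equation of $\sigma\mathbf{x}$ at $x$ and summing over $v$, we get
$$\sum_{y\in\sigma\mathbf{x}}\lambda_\ell(x,y)\geq\frac{\log\ell}{\ell\,[K:\Q]}.$$
By the definition of $F$, the orbits $\mathbf{x}$ and $\sigma\mathbf{x}$ are distinct and hence disjoint. By Lemma \ref{lemtree}, Theorem \ref{thmgcd} applies to each pair $(x,y)$. There are at most $D$ such pairs and $h(y)=h(x)$, so the proposition follows.

{\it Case 2: The prime $\mathfrak{l}$ is unramified in $F$.} Let $\sigma\in\Gal(F/K)$ be the Frobenius element, which is the same for all $v\mid\mathfrak{l}$. Apply the $\ell$-th power map of $\mathcal{O}/\ell$ to the reduction of $x$, and lift the resulting point to $z\in\mathcal{X}(\mathcal{O})$. The $\ell$-th power map restricts to $\sigma$ on the integers of $F_v$ modulo $\ell$. Hence $z$ lies on $\sigma\mathbf{x}$ modulo $\ell$.

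Let $T_\ell x$ be the sum of the $\ell+1$ points given by the quotients of $E_x$ by its subgroups of order $\ell$, with the induced level structures. The closure of the correspondence $T_\ell$ in $\mathcal{X}\times\mathcal{X}$ is a Cartier divisor which is finite over the first factor. By the Eichler--Shimura relation it contains the graph of Frobenius on the special fibre. Hence $z$ also lies on $T_\ell x$ modulo $\ell$. We have shown that
$$\sum_{y\in\sigma\mathbf{x}}\lambda_v(z,y)\geq\log\ell\qquad\text{and}\qquad\sum_{x_1\in T_\ell x}\lambda_v(z,x_1)\geq\log\ell.$$
Now $\lambda_v(x_1,y)\geq\min(\lambda_v(z,x_1),\lambda_v(z,y))$, and $\sum_{i,i'}\min(a_i,b_{i'})\geq\min(\sum a_i,\sum b_{i'})$ for nonnegative $a_i$ and $b_{i'}$. Summing over $v$, we get
$$\sum_{x_1\in T_\ell x}\ \sum_{y\in\sigma\mathbf{x}}\lambda_\ell(x_1,y)\geq\frac{\log\ell}{[K:\Q]}.$$
If there is a cyclic isogeny $E_y\to E_{x_1}$, then $\ell$ divides its degree exactly once, by Lemma \ref{lemtree}. In particular $x_1\neq y$, and Theorem \ref{thmgcd} applies to each pair $(x_1,y)$. There are at most $(\ell+1)D$ pairs and $h(x_1)\ll h(x)\log\ell$. The proposition follows again.
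\end{proof}

By the Chebotarev density theorem, for every integer $Q\geq2$ the least prime $\ell\nmid6Q$ that splits completely in $K$ satisfies
\begin{equation}\label{eqcheb}
\ell\ll_K\log Q.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmisogeny}]
We may assume that $N\geq3$. Let $\ell$ be the least prime which splits completely in $K$, does not divide $6N$, and is not an isogeny prime of $E$. Let $N_1$ be the product of $N$ and all the primes below $\ell$ that split completely in $K$ and do not divide $6N$. These are isogeny primes of $E$, so $E$ has an $L$-rational cyclic subgroup of order $N_1$. It defines a point of $X_0(N_1)$ of degree at most $D$ over $\Kab$. By \eqref{eqcheb} we have $\ell\ll_K\log N_1$. Proposition \ref{propmain} now gives $N_1^{1/6-\varepsilon}\ll_KD\,h(E)$. Since $N\leq N_1$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmserre}]
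The field $L$ contains all roots of unity, so $H=\Gal(L(E[p])/L)$ is a subgroup of $\SL_2(\F_p)$. Assume that $p\geq5$ and that $H$ is a proper subgroup. By Dickson's classification (see \cite[\S2]{serre}), either $H$ lies in a Borel subgroup, or its projective image has order at most $60$, or it lies in the normalizer of a Cartan subgroup. In the first two cases $E$ has a subgroup of order $p$ which is rational over an extension of $L$ of degree at most $60$, and Theorem \ref{thmisogeny} gives the required bound.

In the third case $E$ defines a point of degree at most $2D$ over $\Kab$ on the curve $Y$ attached to an order of Cartan type with $N=p^2$. By Theorem \ref{thmisogeny}, the product of the isogeny primes of $E$ is $O_K((D\,h(E))^7)$. So by \eqref{eqcheb} we can apply Proposition \ref{propmain} with a prime $\ell\ll_K\log(p\,D\,h(E))$. This gives $p\ll_K(D\,h(E))^{3+\varepsilon}$.
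\end{proof}

\begin{proof}[Proof of Corollary \ref{corfamily}]
The number $j(\mathcal{E}_\zeta)$ is the quotient of the values of two fixed polynomials at $\zeta$. Its height is therefore bounded independently of $\zeta$. The curve $\mathcal{E}_\zeta$ is defined over $\Kab$, so Theorems \ref{thmisogeny} and \ref{thmserre} apply with $D=1$.
\end{proof}

\begin{example}\label{exsharp}
The CM curve $y^2=x^3-x$ has an endomorphism of degree $p$ over $\Q(i)$ for every prime $p\equiv1\pmod 4$. So Theorem \ref{thmisogeny} fails for curves with complex multiplication. Next, let $E/\Q$ be any non-CM curve. A cyclic subgroup of $E$ of order $2^r$ is defined over a field of degree at most $3\cdot2^{r-1}$, which lies in the solvable extension $\Q(E[2^r])$. Hence the exponent of $D$ in Theorem \ref{thmisogeny} cannot be less than one, and $\Kab$ cannot be replaced by the maximal solvable extension of $K$.
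\end{example}

\end{document}
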